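\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Orbit closures of rational triangles]{The orbit closures of all but finitely many rational triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

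\begin{abstract}
We determine the $GL^+(2,\bR)$--orbit closure of the unfolding of all but finitely many rational triangles. Outside of the right, isosceles and Vorobets-Ward families, and with finitely many further exceptions, the orbit closure is as large as possible. It is a connected component of a stratum when the common denominator of the angles is odd, and the locus of double covers of a component of a stratum of quadratic differentials when it is even.

The proof combines Wright's decomposition of cohomology into Galois conjugates of the tangent space with variational formulas of arbitrary order and a sieve. It also uses results of Eskin, Filip, Mirzakhani and Mohammadi.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background.}

A triangle whose angles are rational multiples of $\pi$ unfolds to a translation surface, on which billiard paths become straight lines. By Eskin-Mirzakhani-Mohammadi \cite{EM, EMM}, the $GL^+(2,\bR)$--orbit closure of this surface is an affine invariant submanifold. This submanifold controls, for example, the growth rate of the number of periodic billiard paths.

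Almost every translation surface has dense orbit in its component of a stratum. This says nothing about triangles, of which there are only countably many. Wright's explicit criterion for density \cite{Wr} does not apply to them in general either, since their periods satisfy many linear relations over a cyclotomic field. Some triangles in fact have closed orbits \cite{Ve}. Mirzakhani and Wright \cite{MW} found infinitely many triangles with dense orbit, and posed the problem of computing the orbit closure attached to each tuple of angles. We solve this problem for triangles, up to a finite set.

\subsection{Statement of results.}

Let $p,q,r$ be positive integers with no common factor, and put $n=p+q+r$. The \emph{triangle $(p,q,r)$} has angles $p\pi/n$, $q\pi/n$, $r\pi/n$. Let $(X,\omega)$ be its unfolding, with no marked points.

If $n$ is odd, let $\cN$ be the connected component of the stratum containing $(X,\omega)$. If $n$ is even, rotation by $\pi$ is an involution of $X$, and the quotient carries a quadratic differential. In this case let $\cN$ be the locus of holonomy double covers of all quadratic differentials in the same component of the same stratum. The orbit closure of $(X,\omega)$ is always contained in $\cN$. We say it is \emph{as large as possible} if it equals $\cN$.

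\begin{thm}\label{T:main}
With finitely many exceptions, the unfolding of a rational triangle has orbit closure as large as possible, unless the triangle is right, is isosceles, or is $(1,2,n-3)$ with $n$ even.
\end{thm}

The three excluded families are already understood. The last consists of the triangles of Vorobets and Ward, whose orbits are closed \cite{Vo, Wa}, and Apisa has computed the orbit closures for the first two \cite{Ap}. So the orbit closure is now known for all but finitely many rational triangles.

There are genuine exceptions, such as the lattice triangles $(2,3,4)$, $(3,4,5)$, $(3,5,7)$ and $(1,4,7)$ \cite{KS, Ho}. We do not determine the list of exceptions, and we give no numerical bound on their denominators.

\head{Counting.} Let $N(L)$ be the number of cylinders of circumference at most $L$ on $(X,\omega)$. These are the unfolded bands of periodic billiard paths.

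\begin{cor}
With the exclusions and exceptions of Theorem \ref{T:main},
\[\lim_{R\to\infty}\frac1R\int_0^R N(e^t)e^{-2t}\,dt\]
has the same value as it does for almost every surface in $\cN$ of the same area.
\end{cor}

\begin{proof}
By \cite[Thm.~2.12]{EMM}, the limit exists and depends only on the area and the orbit closure.
\end{proof}

\subsection{Previous results}

We separate the results that identify an orbit closure from those that decide whether an orbit is closed.

\head{Large orbit closures.} The closest earlier result is the following.

\begin{thm}[\cite{MW}, Thm.~1.4]
Infinitely many rational triangles unfold to a surface whose orbit is dense in a component of a stratum.
\end{thm}

Mirzakhani and Wright also verified density for at least 74 percent of the non-isosceles triangles with $n$ odd and less than $50$. As far as we know, the conclusion of Theorem \ref{T:main} was not previously available even for a set of triangles of positive density. For generic polygons with more sides, see Apisa-Aygun \cite{AA} and the exceptional quadrilaterals of \cite{EMMW}.

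\head{Closed orbits.} Kenyon-Smillie and Puchta classified the acute and right triangles with closed orbit \cite{KS, Pu}. Larsen-Norton-Zykoski did the same for triangles with an angle of at least $3\pi/4$ \cite{LNZ}. In the range where the largest angle lies in $(\pi/2,2\pi/3]$, closed orbits were recently shown to have density zero \cite{AC}. The last two papers rest on a criterion from \cite{MW} for the orbit closure to have rank at least two. There are infinite families of non-lattice triangles to which that criterion does not apply \cite{LNZ}.

\subsection{Tools and motivation.}

Our starting point is the main idea of \cite{Wr}: in absolute cohomology, distinct Galois conjugates of the tangent space to an orbit closure are in direct sum. For a triangle, cohomology is a sum of eigenlines indexed by residues modulo $n$, and the Galois group multiplies the indices by units. So the tangent space is a set $A\subset\bZ/n$ whose dilates by units are pairwise equal or disjoint. This is a multiplicative constraint on $A$.

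By Filip \cite{Fi1}, holomorphic forms in different summands cannot interact as the surface moves in its orbit closure. This is an additive constraint on $A$. Both constraints were used in \cite{MW}, with the first derivative of the period matrix along the Teichm\"uller disc, following an idea of McMullen \cite{Mc}.

We add two things. The first is a variational formula that applies to derivatives of any order, and in every direction already known to lie in $A$. The second is an argument of sum-product type showing that the two constraints force $A$ to be as large as it can be. Here we first prove that $|A|\geq n^{1-o(1)}$. Wright's inequality between dimension and degree then makes the degree of the field of definition $n^{o(1)}$. Gauss sums give the same bound for its conductor, and a sieve finishes the proof.

\head{Organization.} Section \ref{S:blocks} translates the Galois decomposition into the language of residues, and Section \ref{S:link} proves the variational result, which we call the Linking Theorem. Section \ref{S:count} contains the counting lemmas. The lower bound on $|A|$ is proved in Section \ref{S:large}, and $A$ is determined in Section \ref{S:full}. The final section treats relative periods and proves Theorem \ref{T:main}.

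\section{Unfoldings and Galois conjugate blocks}\label{S:blocks}

Write $(p_1,p_2,p_3)=(p,q,r)$, and set
\[\theta_s=p_s/n,\qquad d_s=\gcd(p_s,n),\qquad n_s=n/d_s.\]
The $d_s$ are pairwise coprime. The surface $X$ is the normalization of $w^n=z^{p}(z-1)^{q}$, and up to scale $\omega=z^{\theta_1-1}(z-1)^{\theta_2-1}dz$. We call $z=0,1,\infty$ the vertices $1,2,3$, and write $\Sigma\subset X$ for their preimage. There are $d_s$ points over vertex $s$, and $\omega$ has a zero of multiplicity $p_s/d_s-1$ at each. Let $Z\subset\Sigma$ be the set of zeros.

Let $\zeta=e^{2\pi i/n}$, and let $g$ be the automorphism $w\mapsto\zeta w$. A function, form or cohomology class has \emph{weight} $x\in\bZ/n$ if $g^*$ multiplies it by $\zeta^x$. Let $\xi$ be a local coordinate on the sphere at a vertex. We say a function has \emph{order} $y$ over that vertex if it is asymptotic to a nonzero multiple of $\xi^{y/n}$. For forms we use $\xi^{y/n}d\xi/\xi$ instead. Thus a form of positive order is holomorphic, and a form of order zero has nonzero residue.

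Suppose $y_1+y_2+y_3=n$ and $y_s\equiv xp_s \pmod n$ for all $s$. Then
\[\omega[y_1,y_2,y_3]=z^{y_1/n-1}(z-1)^{y_2/n-1}dz\]
is a meromorphic form on $X$ of weight $x$, with order $y_s$ over vertex $s$.

For $x\in\bZ/n$, let $x_s\in\{0,\ldots,n-1\}$ be the residue of $xp_s$. We call $(x_1,x_2,x_3)$ the \emph{coordinates} of $x$, and say $x$ is \emph{nondegenerate} if none is zero. Units are nondegenerate. Define
\[S=\{x \text{ nondegenerate}: x_1+x_2+x_3=n\}.\]
If $x$ is nondegenerate, exactly one of $\pm x$ is in $S$.

The following facts are standard; see for example \cite[Section 6]{MW}. The weight $x$ subspace $H_x\subset H^1(X,\bC)$ is a line if $x$ is nondegenerate, and is zero otherwise. For $x\in S$ it is spanned by the holomorphic form $\omega_x=\omega[x_1,x_2,x_3]$. The cup product pairs $H_x$ only with $H_{-x}$. The kernel of $\pr:H^1(X,Z,\bC)\to H^1(X,\bC)$ is the space of functions on $Z$ modulo constants. For $x\neq0$, its weight $x$ subspace is a line if $x_s=0$ for a vertex $s$ lying under $Z$, and is zero otherwise.

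Let $\cM$ be the orbit closure of $(X,\omega)$. The self-crossings of $\cM$ form a proper closed invariant subset, so $(X,\omega)$ is not one of them. Hence near $(X,\omega)$, in period coordinates, $\cM$ is a single subspace $T\subset H^1(X,Z,\bC)$. We use the following results, which hold for every affine invariant submanifold.

\begin{thm}[Wright, Filip]\label{T:WF}
\
\begin{enumerate}
\item The distinct Galois conjugates $V_\rho$ of $\pr(T)$ are indexed by the embeddings of the field of definition of $\cM$. There is a flat decomposition $H^1=(\bigoplus_\rho V_\rho)\oplus W$, with $W$ the symplectic complement of $\bigoplus_\rho V_\rho$ \cite{Wr}.
\item At every point of $\cM$, the spaces $H^{1,0}$ and $H^{0,1}$ are the sums of their intersections with these summands \cite{Fi1}.
\item The tangent space is a mixed Hodge substructure of relative cohomology \cite{Fi2}. That is, at every point of $\cM$, a holomorphic form whose absolute class is in $\pr(T)$ has relative class in $T$.
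\end{enumerate}
\end{thm}

For closed orbits, the first two statements are due to M\"oller \cite{Mo}. The next lemma follows the approach of \cite[Section 7]{MW}.

\begin{lem}\label{L:blocks}
There is a set $A=-A$ of nondegenerate residues, containing $1$, such that $\pr(T)=\bigoplus_{a\in A}H_a$. The sets $uA$, for $u$ a unit, are pairwise equal or disjoint. The set $U$ of units in $A$ is a subgroup of $(\bZ/n)^\times$ of index at most $n/|A|$.
\end{lem}

\begin{proof}
Changing the marking by $g$ has the same effect on $(X,\omega)$ as multiplying $\omega$ by $\zeta$. Hence $g^*T=T$, which gives the set $A$. It contains $1$ because $\omega\in T$, and it is symmetric because $T$ is defined over $\bR$.

An automorphism of $\bC$ taking $\zeta$ to $\zeta^u$ takes $H_a$ to $H_{ua}$. So the $V_\rho$ correspond to the sets $uA$, which are equal or disjoint by Theorem \ref{T:WF}. Since $u\in uA$, the stabilizer of $A$ is $U$. Counting residues gives the bound on its index.
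\end{proof}

The \emph{blocks} are the sets $uA$, together with the set of all remaining nondegenerate residues. They correspond to the summands in Theorem \ref{T:WF}, and each is symmetric. Write $x\sim b$ if $x$ and $b$ are in the same block. If $b$ is a unit, this means that $x/b\in A$.

\section{The Linking Theorem}\label{S:link}

A \emph{lift} of $t\in\bZ/n$ is a vector $\lambda\in\bZ^3$ with $\lambda_1+\lambda_2+\lambda_3=0$ and $\lambda_s\equiv tp_s\pmod n$ for all $s$.

\begin{thm}[The Linking Theorem]\label{T:link}
Let $t\in 1+A$, let $\lambda$ be a lift of $t$, and let $k\geq1$. Suppose $x,b\in S$ satisfy $x+b=kt$, and that for all $s$
\[x_s-(k-1)\lambda_s\geq0\qquad\text{and}\qquad x_s-k\lambda_s>-n.\]
Suppose there is exactly one $s$ for which both $x_s-k\lambda_s<0$ and $b_s/p_s\notin\{1,\ldots,k-1\}$. Then $x\sim b$.
\end{thm}

\begin{cor}\label{C:link}
If $x,b\in S$ and $x+b\in 1+A$, then $x\sim b$. In particular, if $t\in1+A$ and $u$ is a unit with $u,t-u\in S$, then $t/u\in1+A$.
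\end{cor}

\begin{proof}
Take $k=1$ and $\lambda=(x_1+b_1,\,x_2+b_2-n,\,x_3+b_3-n)$.
\end{proof}

The case $t=2$ of the corollary is the criterion of Mirzakhani-Wright.

\subsection{A family of surfaces in $\cM$.}
Fix $t\in1+A$, a lift $\lambda$, and $x\in S$. We deform $X$ by regluing discs, in the manner of a Schiffer variation.

The form $\eta=\omega[p_1-\lambda_1,p_2-\lambda_2,p_3-\lambda_3]$ has weight $1-t\in A$. This weight is nondegenerate, so $\eta$ has no residues. Let $P$ be a point over vertex $s$. Let $F_P$ and $G_P$ be the local primitives of $\omega$ and $\eta$ whose expansions in powers of $\xi$ have no constant term. Then $h_P=G_P/F_P$ has order $-\lambda_s$, and $g^*h_{g(P)}=\zeta^{-t}h_P$. Put $\kappa_s=p_s/d_s$. The function $u_P=F_P^{1/\kappa_s}$ is a local coordinate at $P$, and has order $d_s$.

Let $X^\circ$ be the complement of small closed discs around the points of $\Sigma$. For small $\tau\in\bC$, the function
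\[u_{P,\tau}=u_P(1+\tau h_P)^{1/\kappa_s}\]
embeds a fixed annulus in $X^\circ$ around $P$ into the plane. Use it to glue in a disc centered at $u_{P,\tau}=0$. This gives a holomorphic family of closed surfaces $X_\tau\supset X^\circ$. On each annulus $\omega+\tau\eta=d(u_{P,\tau}^{\kappa_s})$, so $\omega+\tau\eta$ extends to a holomorphic form $\omega_\tau$ on $X_\tau$, in the same stratum as $\omega$.

The relative periods of $\omega_\tau$ are obtained by integrating $\omega+\tau\eta$ in $X^\circ$ and using the primitives $F_P+\tau G_P$ at the ends. They are therefore affine in $\tau$, and their derivative is a class of weight $1-t$. The subspace of $H^1(X,Z,\bC)$ of this weight is a line, and it lies in $T$. Hence $(X_\tau,\omega_\tau)\in\cM$.

Let $\alpha_\tau$ be the unique holomorphic form on $X_\tau$ whose class lies in $[\omega_x]+H^{0,1}(X)$. It depends holomorphically on $\tau$. By Theorem \ref{T:WF}(2) and uniqueness, its class stays in the summand containing $H_x$. On $X^\circ$, write
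\[\alpha_\tau=\omega_x+\tau\alpha_1+\tau^2\alpha_2+\cdots.\]
Each $\alpha_m$ is holomorphic on $X^\circ$ and exact on the annuli. So it defines a class $[\alpha_m]\in H^1(X,\bC)$, which lies both in $H^{0,1}(X)$ and in the summand containing $H_x$.

\subsection{The first nonzero coefficient.}
For each integer $j\geq0$, the form $u_{P,\tau}^j\alpha_\tau$ is holomorphic on the glued disc, so its integral around the annulus is zero. Suppose $\alpha_1=\cdots=\alpha_{m-1}=0$. Taking the coefficient of $\tau^m$ gives
\begin{equation}\label{E:res}
\oint u_P^j\,\alpha_m=-\binom{j/\kappa_s}{m}\oint u_P^j\,h_P^m\,\omega_x.
\end{equation}
The integrand on the right has order $jd_s+x_s-m\lambda_s$.

\begin{lem}\label{L:vanish}
If $x_s-m\lambda_s\geq0$ for all $s$, then $\alpha_1=\cdots=\alpha_m=0$.
\end{lem}

\begin{proof}
The hypothesis also holds for smaller $m$, so by induction we may use \eqref{E:res}. Its right side vanishes for $j=0$ because of the binomial coefficient, and for $j>0$ because the order is positive. So the Laurent series of $\alpha_m$ on each annulus has no polar part, and $\alpha_m$ extends holomorphically to $X$. Its class is in $H^{0,1}(X)$, so it is zero.
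\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:link}}]
By Lemma \ref{L:vanish}, \eqref{E:res} holds for $m=k$. Let $B_P$ be the primitive of $\omega_b$ vanishing at $P$. By Stokes' theorem, the cup product of $[\alpha_k]$ and $[\omega_b]$ is $\pm\sum_P\oint B_P\alpha_k$.

The expansion of $B_P$ in powers of $u_P$ begins with $j=b_s/d_s$. The integer $b_s+x_s-k\lambda_s$ is a multiple of $n$. By hypothesis it is nonnegative, and it is zero exactly when $x_s-k\lambda_s<0$. So only the first term of $B_P$ can contribute, and
\[\oint B_P\,\alpha_k=-\binom{b_s/p_s}{k}\oint B_P\,h_P^k\,\omega_x.\]
The integral on the right is nonzero exactly when $x_s-k\lambda_s<0$. It has the same value at all points over vertex $s$, because the integrands have total weight $b-kt+x=0$. The binomial coefficient vanishes exactly when $b_s/p_s\in\{1,\ldots,k-1\}$.

Thus exactly one vertex contributes, and the cup product is nonzero. So the summand containing $H_x$ also contains $H_{-b}$, and $x\sim b$.
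\end{proof}

The same family detects relative directions in $T$.

\begin{lem}\label{L:rel}
Let $a\neq0$ be a residue with $a_j=0$ for a vertex $j$ lying under $Z$. Suppose there is $x\in S\cap A$ with $x-a\in1+A$. Then $T$ contains the line of weight $a$ in $\ker(\pr)$.
\end{lem}

\begin{proof}
The coordinates of $a$ sum to $n$. Take $t=x-a$ and $\lambda_s=x_s-a_s$. By Lemma \ref{L:vanish}, $\alpha_1=0$.

Let $\Psi_P(u,\tau)$ be the primitive of $\alpha_\tau$ on the glued disc with $\Psi_P(0,\tau)=0$. On the annulus, the derivative of $\Psi_P(u_{P,\tau},\tau)$ at $\tau=0$ is
\[\partial_\tau\Psi_P(u_P,0)+G_P\,\omega_x/\omega.\]
This is a primitive of $\alpha_1$, so it is a constant $c_P$. The first term vanishes at $P$, and the second has order $a_s$. Hence $P\mapsto c_P$ is a function of weight $a$ which is nonzero exactly over vertex $j$.

The derivative of $\int_P^Q\alpha_\tau$ at $\tau=0$ is $c_P-c_Q$. So the derivative of the relative class of $\alpha_\tau$ spans the line of weight $a$ in $\ker(\pr)$. Since $x\in A$, Theorem \ref{T:WF}(3) gives that this class lies in $T$ for all $\tau$.
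\end{proof}

\section{Counting residues}\label{S:count}

For the rest of the paper, fix a sequence of triangles with $n\to\infty$, none of which is right, isosceles, or $(1,2,n-3)$ with $n$ even. It suffices to show that $\cM=\cN$ along a subsequence, and we pass to subsequences freely.

Write $Y\la Y'$ or $Y'\ga Y$ if $Y\leq n^{o(1)}Y'$, uniformly in any auxiliary variables. Call a nonnegative quantity \emph{small} if it is at most $n^{-\delta}$ for some fixed $\delta>0$. Along a subsequence, any given quantity is either small or $\ga1$.

An integer $m\leq n^{O(1)}$ has $\la1$ divisors and satisfies $\varphi(m)\ga m$. If it has $\nu(m)$ prime factors, then $3^{\nu(m)}\la1$. By inclusion-exclusion, an interval of length $L\geq n^\delta$ contains $\ga L$ integers prime to $m$. The same is true of $[1,L]$ for every $L\geq1$, since it contains $1$.

\subsection{Residues lie on circles.}
Let $\bT$ be the torus of points in $(\bR/\bZ)^3$ with coordinate sum zero. The map $x\mapsto x\theta$ embeds $\bZ/n$ in $\bT$. The set $S$ is the preimage of the open triangle $\Delta$ on which the three fractional parts are positive and sum to $1$. Write $\|\cdot\|$ for the distance to $0$ in $\bR/\bZ$, and for the maximum of the three distances in $\bT$.

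The lifts of all residues form a lattice $\Lambda$, of index $n$ in the lattice of integer vectors with sum zero. A primitive vector of $\Lambda$ has the form $ev$, where $v$ is primitive in $\bZ^3$ and $e$ divides $n$. Each class $x+e\bZ$ then maps onto $n/e$ equally spaced points of the circle $x\theta+\bR v$.

\begin{lem}\label{L:types}
We can choose $ev$ so that $e|v|/n$ is small and one of the following holds, where $\{i,j,l\}=\{1,2,3\}$.
\begin{enumerate}
\item[(I)] The entries of $v$ are nonzero and have distinct absolute values.
\item[(II)] $(v_i,v_j,v_l)=(1,1,-2)$, $e\la1$, and $e(\theta_i-\theta_j)\in\bZ$.
\item[(III)] $(v_i,v_j,v_l)=(0,1,-1)$ and $e=n_i\la1$.
\end{enumerate}
Every $1/n_s$ is small, except for $1/n_i$ in type \textup{(III)}.
\end{lem}

\begin{proof}
Suppose $n_i\la1$. The multiples of $n_i$ map to a subgroup of order $n/n_i$ of the circle $y_i=0$, which gives (III). The other two $n_s$ are multiples of $d_i=n/n_i$.

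Otherwise we may assume every $1/n_s$ is small. If $\Lambda$ has a primitive vector $ev$ of length $\la1$, we use it. It lifts a generator of $e\bZ/n$. So $v_i=0$ would imply $n_i\mid e$, which is impossible, and $v_i=v_j$ implies $e(\theta_i-\theta_j)\in\bZ$. This gives (I) or (II).

In the remaining case all nonzero vectors of $\Lambda$ have length at least $n^\delta$. A reduced basis $y,y'$ then has lengths $O(n^{1-\delta})$. Only six directions fail (I), so one of $y'+my$ with $0\leq m\leq6$ works.
\end{proof}

For $x,t\in\bZ/n$, let $\mu(x,t)$ be the measure of the set
\[\{\sigma\in\bR/\bZ:\ x\theta+\sigma v\in\Delta\ \text{ and }\ (t-x)\theta-\sigma v\in\Delta\}.\]
This set is a union of $O(|v|)$ arcs.

\begin{lem}\label{L:measure}
In types \textup{(I)} and \textup{(II)}, half of each circle $y+\bR v$ lies in $\Delta$. In type \textup{(III)}, the proportion is $1-\{y_i\}$ if $y_i\neq0$. Furthermore, $\mu=\mu(x,t)$ satisfies the following.
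\begin{enumerate}
\item In type \textup{(I)}, $\|t\theta\|=O(\mu)$.
\item In type \textup{(II)}, $\|t\theta_l\|=O(\mu)$ and $\|t\theta_i\|\cdot\|x(\theta_i-\theta_j)-t\theta_i\|=O(\mu)$.
\item In type \textup{(III)}, suppose $a=\{x\theta_i\}$ and $b=\{(t-x)\theta_i\}$ are nonzero. Then $\mu\geq1-a-b$. If $a+b=1$, then $\mu\geq\min(a,b,\|t\theta_j\|)$.
\end{enumerate}
\end{lem}

\begin{proof}
A point with $y_i\neq0$ is in $\Delta$ exactly when $0<\{y_j\}<1-\{y_i\}$. So in type (III), $\mu$ is the measure of the intersection of the arcs $(0,1-a)$ and $t\theta_j-(0,1-b)$. This gives all the claims for that type.

In the other types, set $f_y(\sigma)=\sum_s\{y_s+\sigma v_s\}$. Almost everywhere, this is $1$ if $y+\sigma v\in\Delta$ and $2$ if $y+\sigma v\in-\Delta$. Its mean is $3/2$, which gives the first claim. It also gives $2\mu=\|f_{x\theta}-f_{(x-t)\theta}\|_{L^1}$.

Put $z_s=e^{2\pi\sqrt{-1}y_s}$. Up to a constant factor, the $k$th Fourier coefficient of $f_y$ is
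\[\sum_{s:\ v_s\mid k}\frac{v_s}{k}\,z_s^{k/v_s}.\]
These sums therefore change by $O(\mu)$ when $y=x\theta$ is replaced by $(x-t)\theta$. Each term is $2\pi$--Lipschitz in $y_s$. In type (I), taking $k=|v_s|$ in increasing order gives $\|t\theta_s\|=O(\mu)$ for each $s$ in turn.

In type (II), the sums for $k=1,2$ are $z_i+z_j$ and $\frac12(z_i+z_j)^2-2z_iz_j$. So $z_iz_j=z_l^{-1}$ changes by $O(\mu)$, which is the first estimate. With $\beta=e^{2\pi\sqrt{-1}t\theta_i}$, the change in $z_i+z_j$ is then $(1-\beta^{-1})(z_i-\beta z_j)+O(\mu)$, which gives the second.
\end{proof}

\subsection{Sifting.}
Start with one class modulo $f$, where $f\mid n$ and $f\la1$, and delete at most two classes modulo each prime dividing $n$. If the resulting set $\cR\subset\bZ/n$ is nonempty, we call it \emph{sifted}. In this case $|\cR|\geq3^{-\nu(n)}n/f\ga n$. For example, the units form a sifted set.

\begin{lem}\label{L:sieve}
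Let $\cR$ be a sifted set.
\begin{enumerate}
\item Let $x\in\cR$, and let $E\subset\bR/\bZ$ be a union of $O(|v|)$ arcs with total measure $\ga1$. Then $\ga n/e$ elements $a\in\cR\cap(x+e\bZ)$ satisfy $a\theta\in x\theta+Ev$.
\item $\cR$ meets $S$, unless the type is \textup{(III)} and $\cR\subset n_i\bZ$.
\item Suppose $\mu(x,t)\ga1$ for all $x\in\cR$ in type \textup{(I)}, or for one $x\in\cR$ in the other types. Then $\ga n$ elements $a\in\cR$ satisfy $a,t-a\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ be the residue lifted by $ev$, and consider $a=x+mfw$ for $0\leq m<n/(ef)$. The condition $a\in\cR$ excludes at most two classes of $m$ modulo each prime dividing $n$, and does not exclude $m=0$. The condition $mef/n\in E$ describes $O(|v|)$ intervals. Inclusion-exclusion on each interval leaves at least
\[3^{-\nu(n)}|E|\frac{n}{ef}-O\big(3^{\nu(n)}|v|\big)\]
values of $m$. Since $e|v|/n$ is small, this proves (1).

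Part (2) follows from (1) and Lemma \ref{L:measure}. Part (3) follows from (1), because $\cR$ meets $\ga e$ classes modulo $e$, and $e\la1$ in types (II) and (III).
\end{proof}

\begin{lem}\label{L:far}
Suppose the type is not \textup{(III)}. Let $t\in1+A$ satisfy $\gcd(t,n)\leq4$ and $\|t\theta\|\ga1$. If two of the angles differ by $\pi/2$, assume also that $\|t\theta_l\|\ga1$, where $l$ is the remaining vertex. Then $|A|\ga n$.
\end{lem}

\begin{proof}
We apply Lemma \ref{L:measure}. In type (I), $\mu(x,t)\ga1$ for all $x$. In type (II) the same holds if $\theta_i-\theta_j=\pm\frac12$. Otherwise, as the triangle is not isosceles, $\|2(\theta_i-\theta_j)\|\geq1/e$. Then one of $x=\pm1$ has $\|x(\theta_i-\theta_j)-t\theta_i\|\geq1/(2e)$, and so $\mu(x,t)\ga1$ for this $x$.

By Lemma \ref{L:sieve}, there are $\ga n$ units $u$ with $u,t-u\in S$. Each gives $t/u\in1+A$ by Corollary \ref{C:link}, and the map $u\mapsto t/u$ is at most four to one.
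\end{proof}

\section{The rank is large}\label{S:large}

\begin{prop}\label{P:large}
Along a subsequence, $|A|\ga n$.
\end{prop}

We know that $2\in1+A$, and for most triangles Lemma \ref{L:far} applies with $t=2$. The remaining triangles have a small angle, and need more work. In this section we order the vertices so that $p<q<r$.

\subsection{The case $\|2\theta\|\ga1$.}

\begin{lem}\label{L:III}
In type \textup{(III)}, $|A|\ga n$.
\end{lem}

\begin{proof}
Since there is no right angle, $\{2\theta_i\}$ is a nonzero multiple of $1/n_i$. If it is not $1/n_i$, choose a unit $x$ with $\{x\theta_i\}=1/n_i$. Lemma \ref{L:measure} gives $\mu(x,2)\geq1/n_i$, and we conclude as in Lemma \ref{L:far}.

If $\{2\theta_i\}=1/n_i$, then $\theta_i>\frac12$, so $i=3$. If $\theta_1\ga1$, we conclude in the same way from $\mu(1,2)\geq\theta_1$.

So assume $\theta_1$ is small. Put $d=d_3\leq n/3$, so that $\lambda=(2p,2q-n,d)$ is a lift of $2$. By Lemma \ref{L:sieve}(1), there are $\ga n$ units $x$ with
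\[x_3=d\qquad\text{and}\qquad 4p+d<x_1<n-d.\]
These lie in $S$, and $x_s-\lambda_s\geq0$ for all $s$. The number $x_s-2\lambda_s$ lies in $(0,n)$ for $s=1,2$, and equals $-d$ for $s=3$. Hence $b=4-x$ is in $S$, and $b_3=d\neq r$. The Linking Theorem with $k=2$ gives $4/x\in1+A$ for all these $x$.
\end{proof}

By Lemmas \ref{L:far} and \ref{L:III}, one possibility remains when $\|2\theta\|\ga1$. It is that $\theta_3=\theta_i+\frac12$, and that $\|2\theta_l\|$ is small for the remaining vertex $l$. Now $\theta_l=\frac12-2\theta_i$, and $\theta_i$ is not small because $\|2\theta\|\ga1$. So $\theta_l$ itself is small, and $l=1$. We treat this case next.

\subsection{Two angles differing by a right angle.}
Assume $\theta_3=\theta_2+\frac12$, and that $\theta_1=k/N$, in lowest terms, is small. Then $n$ is even and $N\mid n\mid4N$. Also $N$ divides $2n_2$ and $2n_3$, so $|\Sigma|$ is bounded.

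\begin{lem}
If $k\geq2$, then $|A|\ga n$.
\end{lem}

\begin{proof}
For odd $x$ we have $\{x\theta_2\}+\{x\theta_3\}=\frac12+\{\frac12-x\theta_1\}$. It follows that $x\in S$ exactly when $0<\{x\theta_1\}<\frac12$.

Consider those $t\in1+A$ which are twice a unit. Let $\cL$ be the set of representatives in $(-N/2,N/2]$ of the classes $tk$ modulo $N$. It contains $2k$ and does not contain $0$. For $L\in\cL$, define
\[J_L=(0,L)\ \text{ if } L>0,\qquad J_L=(N/2-|L|,N/2)\ \text{ if } L<0.\]
If $j\in J_L$ is prime to $N$, choose a unit $u$ with $uk\equiv j\pmod N$. Then $u,t-u\in S$, so $t/u\in1+A$ by Corollary \ref{C:link}. We obtain $L'\in\cL$ with
\begin{equation}\label{E:hyp}
jL'\equiv kL\pmod N.
\end{equation}
Starting from $2k$ and repeatedly taking $j=1$, we see that $\cL$ has an element of size at least $N^{1/4}$.

Now let $L\in\cL$ have maximal absolute value. There are $\ga|L|$ choices of $j$. Put $j'=2j$ if $L>0$, and $j'=2j-N$ if $L<0$. Then $j'L'$ is a nonzero integer of size at most $2L^2$, and by \eqref{E:hyp} it lies in a fixed class modulo $N$. The divisor bound gives $|L|\la1+L^2/N$. Since $|L|\geq N^{1/4}$, this forces $|L|\ga N$. Finally $\gcd(kL,N)\leq2$, so each $L'$ comes from at most two values of $j$. Hence $|A|\geq|\cL|\ga n$.
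\end{proof}

When $k=1$ we use flat geometry. Incommensurable moduli of parallel cylinders are the classical way to show that an orbit is not closed, as in \cite{Vo, Wa, LNZ}. Here we need many independent moduli. We rely on two results.
\begin{itemize}
\item Every horocycle orbit closure contains a horizontally periodic surface. The horocycle orbit closure of such a surface is a torus, whose dimension is that of the $\bQ$--span of the moduli (height over circumference) of its horizontal cylinders \cite{SW}.
\item For $m\geq3$, the numbers $\cot(\pi a/m)$ with $0<a<m/2$ and $\gcd(a,m)=1$ are linearly independent over $\bQ$ \cite{Ok}.
\end{itemize}

\begin{lem}
If $k=1$, then $|A|\ga n$.
\end{lem}

\begin{proof}
Call the vertices of the triangle $O,B,C$. The angles at $O$ and $B$ are $\alpha=\pi/N$ and $\beta=\pi/4-\alpha/2$. Scale so that the altitude from $C$ has length $1$, and cut $X$ along the copies of this altitude. Around each point over $O$ we get a regular $N$--gon with side $2$ and circumradius $R=1/\sin\alpha$. Its vertices lie over $C$, and are zeros of $\omega$. The rest of $X$ consists of isosceles triangles with apex over $B$ and apex angle $2\beta$, one built on each side of each polygon.

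Fix one polygon $\Pi$. Put $\epsilon=0$ if $N$ is even and $\epsilon=\alpha/2$ if $N$ is odd. Rotate $X$ so that a vertex of $\Pi$ is at angle $\epsilon$ from the upward vertical through the center. Horizontal lines through the vertices cut $\Pi$ into strips. A strip lies between heights $R\cos(\chi\pm(\alpha-\epsilon))$, where $\chi$ is an odd multiple of $\alpha$ if $N$ is even, and any multiple of $\alpha$ if $N$ is odd. We use only the strips with $2\alpha\leq\chi\leq\beta-\alpha$, of which there are $\ga n$. Such a strip has height $2R\sin(\alpha-\epsilon)\sin\chi$, and ends on two sides of $\Pi$ making angles $\chi\pm\epsilon$ with the horizontal.

Continue the strip through one of these sides, say with angle $\psi\leq\beta$. Measure heights from the lower endpoint of that side. Two isosceles triangles share a leg at this endpoint, one of them based on the given side. Their bases rise in opposite directions at angles $\psi$ and $2\beta-\psi$. Their other vertices are at heights
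\[2\sin\psi,\qquad 2\sin(2\beta-\psi),\qquad \cos(\beta-\psi)/\sin\beta,\]
and the first of these is the least, because $\psi\leq\beta<\pi/4$. So the strip crosses both triangles without meeting a vertex, and enters a polygon through a side at angle $2\beta-\psi$. This angle is a multiple of $\alpha$, so the new polygon has a vertical axis of symmetry, which the strip reaches. The horizontal distance between the centers of the two polygons is
\[|OB|\,(\sin\psi+\sin(2\beta-\psi))=2|OB|\sin\beta\cos(\beta-\psi).\]

Doing this at both ends gives a horizontal strip joining two vertical axes, of length $4|OB|\sin\beta\cos\epsilon\cos(\beta-\chi)$. The axes consist of copies of sides of the triangle. Elements of the dihedral symmetry group of $X$ are determined by their derivatives, so a single reflection fixes both axes. The strip and its mirror image therefore close up. Both boundaries contain zeros, so they cover a maximal cylinder a whole number of times. Up to a factor independent of $\chi$, the modulus of this cylinder is a nonzero rational multiple of
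\[\frac{\sin\chi}{\cos(\beta-\chi)}=\sin\beta-\cos\beta\,\cot\Big(\frac\pi2-\beta+\chi\Big).\]

The angles $\frac\pi2-\beta+\chi$ are distinct multiples of $\pi/(4N)$ in $(0,\frac\pi2)$. By the divisor bound, $\ga n$ of them have the same reduced denominator. So by \cite{Ok} the moduli span a space of dimension $\ga n$ over $\bQ$. These cylinders persist, with the same heights and circumferences, on every surface in the horocycle orbit closure. By \cite{SW}, $\dim\cM\ga n$. Since $\dim_\bC\cM\leq|A|+|\Sigma|$, the lemma follows.
\end{proof}

\subsection{The case that $\|2\theta\|$ is small.}
We may assume $\theta$ tends to $(0,0,1)$ or to $(0,\frac12,\frac12)$. Accordingly, $2$ has the lift
\[\lambda=(2p,\,2q,\,2r-2n)\qquad\text{or}\qquad\lambda=(2p,\,2q-n,\,2r-n).\]
No entry is zero, so the type is not (III). Let $D=\lambda_s$ be the largest entry, choosing $s=3$ in case of a tie, and let $i,l$ be the other two indices. Then $D/n$ is small and $|\lambda_i|,|\lambda_l|\leq2D$.

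If two angles differ by $\pi/2$, then $\lambda_1=\lambda_3$ and $s=3$. So the extra hypothesis of Lemma \ref{L:far} is vacuous when $s\neq3$.

\begin{lem}\label{L:three}
If $r=q+2p$ and $p\in\{1,2,4\}$, then $|A|\ga n$.
\end{lem}

\begin{proof}
Here $\lambda=p(2,-3,1)$ and $s=1$. We have $2r=n+p$, and $r$ is odd if $p$ is even, so $r$ is a unit. The unit $b=1/r$ has coordinates $(2,n-3,1)$.

Suppose $p\leq2$ and $3\leq k\leq n/6$. The residue $x=2k-b$ has coordinates $(-2,n+3,-1)+k\lambda$, and lies in $S$. The Linking Theorem applies, since $b_1/p\in\{1,2\}$ and $b_3/r\notin\bZ$. It gives $2k/b=kp\in1+A$ for all these $k$.

Suppose $p=4$, so that $n\equiv2\pmod4$. If $t\in1+A$ is an even integer with $0<t\leq n/6$, then $t-b=(2t-1)b$ has coordinates $(4t-2,\,n-6t+3,\,2t-1)$. Corollary \ref{C:link} gives $t/b=2t\in1+A$. Hence $1+A$ contains a power of two $t\in(n/6,n/3]$. Its third coordinate is $2t$, so $\|t\theta\|\geq\frac13$ and Lemma \ref{L:far} applies.
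\end{proof}

\begin{lem}
If $p_s\mid n$, then $|A|\ga n$.
\end{lem}

\begin{proof}
If $s=3$ then $r>n/2$, so here $s\neq3$.

First suppose that $p_s$ has an odd prime factor $\ell$, or that $4\mid p_s$ and $8\mid n$, in which case put $\ell=4$. At least $\ell/3$ units $u\equiv1\pmod{n/\ell}$ satisfy $2u\neq2$. For these, $u_s=p_s$ and $u\theta_i=\theta_i+\gamma$, where the $\gamma$ are distinct multiples of $1/\ell$ other than $0$ and $\frac12$. Both $u$ and $2-u$ are in $S$ unless $\gamma$ is within $o(1)$ of $0$ or $\frac12$. This excludes at most $o(1)\cdot\ell$ values, leaving at least $\ell/4$.

By Corollary \ref{C:link}, we get at least $\ell/8$ distinct elements $t=2/u$ of $1+A$, all congruent to $2$ modulo $n/\ell$ and different from $2$. One of them has $\|(t-2)\theta\|\geq1/16$, and Lemma \ref{L:far} applies to it.

Next suppose $p_s=4$ and $n\equiv4\pmod8$. Put $b=2+n/4$, which is a unit, and $x=2-n/4$. Then $x_s=b_s=8=\lambda_s$, and the other coordinates of $x$ and $b$ are within $O(1)$ of $n/4$ or $3n/4$. Since $b_s/p_s=2$, the Linking Theorem applies with $k=2$. So $1+A$ contains $t=4/b=2+n/2$, and Lemma \ref{L:far} applies again.

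This leaves $p_s\in\{1,2\}$. If $s=2$, the triangle is $(1,2,n-3)$ with $n$ even, which is excluded. If $s=1$, then $\lambda_3=r-q-p$ is nonzero, lies strictly between $-p$ and $2p$, and is even when $p=2$. Hence $r=q+2p$, and Lemma \ref{L:three} applies.
\end{proof}

\begin{lem}
If $p_s\nmid n$, then $|A|\ga n$.
\end{lem}

\begin{proof}
We may assume Lemma \ref{L:three} does not apply. Let $\cU$ be the set of units $u$ such that $0<u_s\leq D$ and $p_s\nmid u_s$, and such that no lift of $u$ lies on the segment from $0$ to $\lambda$. We first show that $|\cU|\ga D$.

Put $d=d_s$ and $L=D/d$. For each $j\in[1,L]$ prime to $n_s$, there are $\varphi(n)/\varphi(n_s)\ga d$ units with $u_s=jd$. The condition $p_s\nmid u_s$ excludes nothing if $s=3$. Otherwise it excludes only $j=L/2$ and $j=L$, and $L/2=p_s/d\geq2$. So $j=1$ is never excluded.

The points of $\Lambda$ on the segment are multiples of a primitive vector $y\in\Lambda$, with $y_s=hd>0$. If $y$ does not lift a unit, none of these points does. If $h\geq2$, we avoid them by taking $j$ prime to $h$. If $\varphi(n)>\varphi(n_s)$, they account for at most half of the units with a given $j$. In each of these cases $|\cU|\ga Ld=D$.

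Otherwise $y$ lifts a unit, its largest entry is $d$, and either $d=1$, or $d=2$ with $n_s$ odd. The entries of $y$ are nonzero, and they are distinct because the triangle is not isosceles. So $d=2$, and $y$ is a permutation of $(2,1,-3)$. Since $\lambda=Ly$ lifts $2$ and $n$ is even, $L$ is even. Now we use even $j$, for which $jy$ does not lift a unit. This gives $|\cU|\ga D$ unless $j=2$ is excluded, which happens only if $s\neq3$ and $L=p_s=4$. For $s=2$ this would make $p,q,r$ all even. For $s=1$ it gives $\lambda=(8,-12,4)$, which is covered by Lemma \ref{L:three}. This proves $|\cU|\ga D$.

Next we discard the elements of $\cU$ near the origin. Let $\epsilon\ga1$, and consider the box $|y_s|\leq D$, $|y_i|\leq\epsilon n$ in the plane of $\Lambda$. It contains $\lambda$. Any $u\in\cU$ with $\|u\theta_i\|\leq\epsilon$ has a lift in the box which is independent of $\lambda$. A symmetric convex region containing two independent lattice vectors has $O(\text{area}/\text{covolume})$ lattice points. So there are $O(\epsilon D)$ such $u$. Take $\epsilon$ to be a sufficiently small constant times $|\cU|/D$, and discard them. At least half of $\cU$ remains.

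The remaining $u$ lie in $S$, and $u_i,u_l\in[\epsilon n/2,\,n-\epsilon n/2]$. Let $2\leq k\leq K=\epsilon n/(10D)$. Then $x=2k-u$ is in $S$, with coordinates
\[x_s=kD-u_s,\qquad x_i=n-u_i+k\lambda_i,\qquad x_l=n-u_l+k\lambda_l.\]
The Linking Theorem applies with $b=u$, and gives $2k/u\in1+A$.

Since $1/K$ is small, there are $\ga KD\ga n$ such pairs $(k,u)$ with $k$ prime to $n$. Suppose $k/u=k'/u'$. Then $ku'_s$ and $k'u_s$ are congruent modulo $n$ and lie in $(0,n)$, so they are equal. Given $k$ and $u'$, there are thus $\la1$ choices of $k'$, and each determines $u$. By Cauchy-Schwarz, $k/u$ takes $\ga n$ values, and hence so does $2k/u$.
\end{proof}

This covers all cases, and proves Proposition \ref{P:large}.

\section{From large rank to full rank}\label{S:full}

By Proposition \ref{P:large} and Lemma \ref{L:blocks}, the group $U$ has index $\la1$, and so $|U|\ga n$. The field of definition of $\cM$ is the subfield of $\bQ(\zeta)$ fixed by $U$. We now bound its conductor.

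\begin{lem}\label{L:conductor}
There is a divisor $f\la1$ of $n$ such that $U$ contains every unit congruent to $1$ modulo $f$.
\end{lem}

\begin{proof}
Let $\cC=U$ in types (I) and (II). In type (III), let $\cC$ consist of the elements of $U$ congruent to $-1$ modulo $n_i$. Since $-1\in U$, we have $|\cC|\ga n$ in all cases. At most $(2\epsilon+1/n_s)n$ residues $t$ satisfy $\|t\theta_s\|\leq\epsilon$. So after discarding half of $\cC$, we may assume that $\|(1+c)\theta_s\|\ga1$ for all $c\in\cC$ and all $s$ for which $1/n_s$ is small.

By Lemma \ref{L:measure}, $\mu(1,1+c)\ga1$ for $c\in\cC$, and in type (I) $\mu(x,1+c)\ga1$ for all $x$. The set of $a$ for which both $a$ and $1+c-a$ are units contains $1$, and so is sifted. Lemma \ref{L:sieve}(3) now gives $\ga n^2$ pairs of units $a,b\in S$ with $a+b-1\in\cC$. For each pair, $a/b\in U$ by Corollary \ref{C:link}.

Let $\chi$ be a Dirichlet character modulo $n$ which is trivial on $U$, and put $\phi=\chi\cdot1_S$. Write $\widehat\phi(h)=\sum_a\phi(a)\zeta^{-ha}$. By Fourier inversion, Cauchy-Schwarz and Parseval,
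\[n^2\la\sum_{a+b-1\in\cC}\phi(a)\overline{\phi(b)}\leq n\max_h|\widehat\phi(h)|.\]
On units, $1_S(a)=2-\sum_s\{a\theta_s\}$. The right side is a combination of additive characters whose coefficients have absolute sum $O(\log n)$. Hence $|\widehat\chi(h)|\ga n$ for some $h$.

Let $m$ be the additive order of $h$. For units $u$ we have $\widehat\chi(uh)=\overline{\chi(u)}\widehat\chi(h)$. So the conductor of $\chi$ divides $m$, and Parseval gives $\varphi(m)|\widehat\chi(h)|^2\leq n^2$. Thus the conductor is $\la1$, uniformly in $\chi$.

Let $f$ be the least common multiple of these conductors. For each prime $\ell\mid f$, the characters whose conductor is not divisible by the full power of $\ell$ in $f$ form a proper subgroup. So the average of the logarithms of the conductors is at least $\frac12\log f$, and $f\la1$. Since $U$ is the common kernel of the $\chi$, the lemma follows.
\end{proof}

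\begin{prop}\label{P:full}
Along a subsequence, $A$ contains every nondegenerate residue if $n$ is odd, and every odd nondegenerate residue if $n$ is even.
\end{prop}

\begin{proof}
Enlarge $f$ so that it is even if $n$ is even, and divisible by $n_i$ in type (III). If $n$ is even, we consider only odd classes modulo $f$. Call a class \emph{good} unless the type is (III) and the class is divisible by $n_i$. Every good class meets $S$, by Lemma \ref{L:sieve}(2).

Let $x,x'\in S$ lie in the same good class. The residues $b\equiv-x\pmod f$ for which $x+b-1$ and $x'+b-1$ are units form a sifted set, so one of them is in $S$. These two units are $-1$ modulo $f$, so they lie in $U$. By Corollary \ref{C:link}, $x\sim b\sim x'$.

Thus the elements of $S$ in the class of $x$ lie in one block, and the elements of $S$ in the class of $-x$ lie in the same block. Blocks are symmetric, so all nondegenerate residues in the class of $x$ lie in a single block $B(x)$, and $B(x)=B(-x)$. Note that $B(1)=A$.

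Suppose the classes of $x\in S$ and $x-2$ are both good. As above, there is $b\in S$ with $b\equiv2-x\pmod f$ and $x+b-1\in U$. Hence $B(x)=B(x-2)$.

Suppose instead that $x$ is good but $x-2$ is not. Then the type is (III), and we number the vertices so that $i=1$. Since $n_1\geq3$, the class of $x-4$ is good. We show that $B(x)=B(x-4)$.

Put $m=n\{2\theta_1\}$, so that $m$ and $n-m$ are both $\ga n$. Each class modulo $f$ consists of points spaced $f/n$ apart on a circle where the first coordinate is constant. So we can choose $t\equiv2\pmod f$ with $t-1$ nondegenerate, a lift $\lambda$ of $t$, and $x$ within its class, such that $\lambda_1=x_1=m$ and
\[\lambda_2,\lambda_3=-\tfrac m2+O(f),\qquad x_2,x_3=\tfrac{n-m}2+O(f).\]
Then $t-1\in B(1)=A$. For $s=2,3$ we have $x_s-\lambda_s>0$ and $0<x_s-2\lambda_s<n$. So $b=2t-x$ is in $S$, with $b_1=m\neq p_1$. The Linking Theorem with $k=2$ gives $B(x)=B(4-x)=B(x-4)$.

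Repeatedly subtracting $2$ from $1$ passes through every class under consideration. Hence $B(x)=A$ for all good classes.
\end{proof}

\section{Relative periods}

\begin{proof}[\textbf{Proof of Theorem \ref{T:main}}]
If the theorem were false, there would be a sequence as in Section \ref{S:count} with $\cM\neq\cN$ throughout. Pass to a subsequence as in Proposition \ref{P:full}.

Suppose $n$ is odd. Then $\pr(T)=H^1(X,\bC)$. By \cite[Thm.~1.1]{MW}, an affine invariant submanifold with this property is a component of a stratum or consists of hyperelliptic surfaces. A hyperelliptic involution of $X$ would commute with $g$ and negate $\omega$. It would descend to an orientation preserving isometry of $X/\langle g\rangle$, which is the double of the triangle. The three cone angles are distinct, so this isometry would be the identity, and the involution would be a power of $g$. This is impossible since $n$ is odd. Hence $\cM=\cN$.

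Suppose $n$ is even. The dimension of $\cN$ is that of the $(-1)$--eigenspace of $g^{n/2}$ on $H^1(X,Z,\bC)$, which is the sum of the subspaces of odd weight. Those of nondegenerate weight lie in $T$ by Proposition \ref{P:full}.

Let $a$ be an odd weight occurring in $\ker(\pr)$. The residues $x$ for which $x-a-1$ is a unit form a sifted set. It contains $a$ and $a+2$, so it is not contained in any $n_i\bZ$. By Lemma \ref{L:sieve}(2), it contains some $x\in S$. Both $x$ and $x-a-1$ are odd and nondegenerate, so they lie in $A$. By Lemma \ref{L:rel}, the line of weight $a$ lies in $T$.

Thus $\cM$ has the same dimension as $\cN$, and so contains an open subset of $\cN$. Since $\cM$ is closed and invariant, and almost every orbit in $\cN$ is dense, $\cM=\cN$. In both cases we have a contradiction.
\end{proof}

\end{document}
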